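# Non-negatively curved manifolds and maximal symmetry rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Maximal Symmetry Rank Conjecture in every dimension. A torus acting effectively and isometrically on a closed, simply connected $n$-manifold of non-negative sectional curvature has rank at most $\lfloor 2n/3\rfloor$. In the case of equality the manifold is equivariantly diffeomorphic to a free linear torus quotient of a product of spheres.

## 0. Introduction

The *symmetry rank* of a closed Riemannian manifold is the rank of its isometry group. Under a curvature condition one asks for its largest value, and for the manifolds attaining it. For positive sectional curvature the answer is due to Grove and Searle [GrS]. For positive quaternionic Kähler manifolds, Fang [Fa] treated ranks near the maximum by combining second variation with an induction over totally geodesic submanifolds. The goal behind that work was the LeBrun–Salamon conjecture, of which proofs have now been announced [Op], [HLW].

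For non-negative sectional curvature, Galaz-García and Searle [GaS] and Escher and Searle [ES] proposed the Maximal Symmetry Rank Conjecture:

*A closed, simply connected, non-negatively curved $n$-manifold has symmetry rank at most $\lfloor 2n/3\rfloor$, with equality only for free linear torus quotients of products of spheres.*

The classification was known for $n\le 9$, and the bound for $n\le 12$ ([GaS], [GK], [ES]). In general the conjecture was known to follow from Bott's conjecture on rational ellipticity ([GKR], [ES]). The purpose of this paper is to prove it unconditionally.

Throughout, $M$ is a closed, simply connected $n$-manifold with a smooth metric of non-negative sectional curvature, and $T=T^k$ acts effectively and isometrically on $M$. A *facet* is a codimension two component of the fixed point set of a circle in $T$.

**Theorem A.**

(A1) *$k\le 2n/3$.*

(A2) *If $k=\lfloor 2n/3\rfloor$ and $n>0$, then the action has a facet.*

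Statement (A2) is the substantial part, and its hardest case is $n\equiv1 \pmod 3$. Indeed, on $(S^3)^c\times S^1$ a generic subtorus $T^{2c}\subset T^{2c+1}$ has rank $\lfloor 2n/3\rfloor$, has no facet, and contains no parallel field. The proof has to recognize the local geometry of this example and recover the circle factor from it.

An induction over facets gives the following.

**Theorem 0.1.** *If $k=\lfloor 2n/3\rfloor$, then the action is isotropy-maximal, that is, some isotropy group has dimension $n-k$.*

Together with [ES], this settles the conjecture.

**Theorem B.** *If $k=\lfloor 2n/3\rfloor$, then $M$ is equivariantly diffeomorphic to one of the following manifolds with a linear action. All quotients are free and linear.*

- *$n=3m$: $\ (S^3)^m$.*
- *$n=3m-1$: $\ S^5\times(S^3)^{m-2}$, $\ (S^3)^m/T^1$.*
- *$n=3m-2$: $\ S^4\times(S^3)^{m-2}$, $\ S^7\times(S^3)^{m-3}$, $\ S^5\times S^5\times(S^3)^{m-4}$, $\ (S^5\times(S^3)^{m-2})/T^1$, $\ (S^3)^m/T^2$.*

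The idea of the proof of Theorem A is as follows. The orbits are flat, so by the Gauss equation they have non-positive extrinsic curvature. When $k=\lfloor 2n/3\rfloor$, this forces either a local product structure on the orbit space or a local parallel vector field on $M$. In the first case we follow the flat factor, or apply Bochner's method. In the second case we show that the parallel field lives on a convex set, and we apply induction to the soul of that set.

The use of the Gauss equation for torus orbits goes back to Wilking (see [Mo]). The basic algebraic inequality is Florit's [Fl], which builds on Otsuki's lemma, and its equality case was studied by Florit and Zheng [FZ]. We reprove both in Lemma 3.3, since we need to go two steps below equality.

In Section 1 we collect preliminaries. In Section 2 we deduce Theorems 0.1 and B from Theorem A. Section 3 contains the linear algebra, Section 4 the local geometry, and Section 5 the convexity arguments. In Section 6 we prove Theorem A.

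## 1. Torus actions in non-negative curvature

We use the following known results.

**Theorem 1.1** ([ES]; see [DES, §2] for a step completed by Wiemeler). *(i) If the action is isotropy-maximal, then $M$ is equivariantly diffeomorphic to a free linear torus quotient of a product of spheres of dimensions at least $3$, with the action induced by the standard maximal torus. (ii) If $n\le9$ and $k=\lfloor 2n/3\rfloor$, then the action is isotropy-maximal.*

**Theorem 1.2** ([Sp], [DES, §2]). *Every facet has cyclic fundamental group.*

**Theorem 1.3** ([CG]). *Assume non-negative sectional curvature.*

*(i) The universal cover of a closed manifold $\Sigma$ is a product $\bar\Sigma\times\mathbb R^l$ with $\bar\Sigma$ compact. Every Killing field of $\Sigma$ is the sum of a Killing field of $\bar\Sigma$ and a parallel field of $\Sigma$. The parallel fields form a space of dimension $b_1(\Sigma)\le l$.*

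*(ii) Let $C$ be compact, connected and locally convex, with non-empty interior and boundary. Then $\operatorname{dist}(\cdot,\partial C)$ is concave. Moreover $C$ has a soul: a closed, totally convex submanifold, invariant under all isometries of $C$, whose normal bundle is diffeomorphic to the interior of $C$.*

**Theorem 1.4** ([Wo]). *A compact, non-negatively curved Alexandrov space of dimension $c$ has at most $2c$ boundary strata (extremal subsets of pure codimension one which meet pairwise in codimension at least two). If it has $2c$, then it is a Euclidean box and the strata are its faces.*

Put
$$p=n-k,\qquad d=2n-3k=2p-k.$$
Thus $k=\lfloor 2n/3\rfloor$ means $0\le d\le2$. We call $d$ the *defect*.

Write $K(u,v)=\langle R(u,v)v,u\rangle\ge0$. If $K(u,v)=0$, then $R(u,v)v=0$. If $K(u,\cdot)=0$, polarization and the Bianchi identity give $R(u,\cdot)=0$.

We regard $\mathfrak t$ as a space of Killing fields and put $J_X=\nabla X$. For $X,Y\in\mathfrak t$ we have $\nabla_XY=\nabla_YX=-\frac12\nabla\langle X,Y\rangle$, and
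$$\nabla_uJ_X=R(u,X),\qquad R(X,Y)=[J_X,J_Y],\qquad \tfrac12\nabla^2\langle X,Y\rangle(v,u)=\langle J_Xu,J_Yv\rangle+\langle R(v,X)u,Y\rangle. \tag{1.1}$$

Let $M_0$ be the set of points with finite isotropy. The quotient $B=M_0/T$ is a Riemannian orbifold, and local statements about it refer to orbifold charts. Let $G$ be the metric of the orbits, viewed as a function $B\to \mathrm{Sym}^2\mathfrak t^*$, and let $H=G^{-1}$. Let $F$ be the $\mathfrak t$-valued curvature form of the horizontal distribution. O'Neill's formula gives
$$K^B(u,v)\ge\tfrac34|F(u,v)|^2. \tag{1.2}$$

Fix a point of $M_0$. Let $V$ be the horizontal space and $E=\mathfrak t^*$. For $x,y\in E$ let $X=Hx$ and $Y=Hy$ be the corresponding elements of $\mathfrak t$. Define
$$\beta(x,y)=\tfrac12\nabla H(x,y)=\nabla_XY\in V,\qquad S(u,v;x,y)=\tfrac12\nabla^2_{u,v}H(x,y).$$
Let $a_x\in\mathfrak{so}(V)$ be the horizontal block of $J_X$, so that $\langle a_xu,v\rangle=\frac12x(F(u,v))$.

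**Lemma 1.5.** *For $x,y\in E$ and $v\in V$,*
$$K(X,v+Y)=S(v,v;x,x)-3|(J_Xv)^{\rm vert}|^2+|a_xv+\beta(x,y)|^2-\langle\beta(x,x),\beta(y,y)+2a_yv\rangle. \tag{1.3}$$

*Proof.* Let $f=\frac12|X|^2$. By (1.1), $K(X,u)=|J_Xu|^2-\nabla^2f(u,u)$. Invariance of $f$ gives $\nabla^2f(Y,u)=\langle\beta(x,x),J_Yu\rangle$. Differentiating $H=G^{-1}$ twice gives $S(v,v;x,x)=-\nabla^2f(v,v)+4|(J_Xv)^{\rm vert}|^2$. Now put $u=v+Y$. ∎

Set
$$\kappa(x,y)=|\beta(x,y)|^2-\langle\beta(x,x),\beta(y,y)\rangle,\qquad Z(x,y)=a_y\beta(x,x)-a_x\beta(x,y).$$
As a polynomial in $v$, (1.3) has constant term $\kappa$ and linear term $2\langle v,Z\rangle$. Hence
$$\kappa(x,y)\ge0,\qquad |Z(x,y)|^2\le \mathrm{const}\cdot|x|^2\kappa(x,y),\qquad S(v,v;x,x)+|a_xv|^2\ge0. \tag{1.4}$$

Finally, let $\gamma$ be a horizontal geodesic with $F(\gamma',\cdot)=0$, and let $h=H(x,x)$ along $\gamma$. Taking $y=0$ in (1.3) gives
$$h''\ge\tfrac32|H'x|^2\ge \tfrac32(h')^2/h. \tag{1.5}$$
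In particular $h$ is convex and $h^{-1/2}$ is concave.

## 2. Maximal symmetry rank

In this section we assume Theorem A in dimensions at most $n$. By (A1), an abelian algebra of Killing fields with defect at most $2$ on a closed, simply connected, non-negatively curved manifold is the Lie algebra of a torus.

*Proof of Theorem 0.1.* We use induction, the case $n=0$ being trivial. Let $N$ be a facet. The algebra $\mathfrak t$ restricts to an algebra of dimension $k-1$ on $N$. It suffices to find a point of $N$ where a $(p-1)$-dimensional subalgebra of the latter vanishes.

If $\pi_1(N)$ is finite, the defect on $\bar N$ is $d-1$, and induction applies. Otherwise Theorems 1.2 and 1.3 show that the universal cover is $\bar N\times\mathbb R$. The projection $\bar{\mathfrak t}$ of our algebra to $\bar N$ cannot have dimension $k-1$, since its defect would be $d-3<0$. So the algebra is $\bar{\mathfrak t}\oplus\mathbb R$, and $\bar{\mathfrak t}$ has defect $d$ and cohomogeneity $p-1$. Again induction applies. ∎

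*Proof of Theorem B.* Apply Theorems 0.1 and 1.1(i). The defect is additive in products. It equals $j-2$ for $S^{2j-1}$ and $j$ for $S^{2j}$, and dividing by a circle raises it by $1$. The condition $d\le2$ leaves the stated list. ∎

## 3. Second fundamental forms of small defect

In this section $E$ is any real vector space and $V$ is a Euclidean space of dimension $p$. A *form* is a symmetric bilinear map $\beta:E\times E\to V$ with $\kappa\ge0$. Its *defect* is $d=2p-\dim E$. Write $\beta_x=\beta(x,\cdot)$ and $A_e=\langle\beta,e\rangle$.

The form is *non-degenerate* if $\beta_x\ne0$ for all $x\neq0$. The *rank* of $x$ is the rank of $\beta_x$. A vector $x$ is *asymptotic* if $\beta(x,x)=0$, and *full* if in addition $\beta_x$ is onto. A non-degenerate form with $p=1$ is a *square* if $\dim E=1$, and a *hyperbolic plane* if it has signature $(1,1)$. Direct sums are taken with orthogonal targets.

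Let $x$ be asymptotic and $y\in\ker\beta_x$. Then $\kappa(x,y)=0$. Expanding $\kappa(x+tu,y+tu')$ to first and second order gives
$$\beta(y,y)\perp\operatorname{im}\beta_x, \tag{3.1}$$
$$|\beta(x,u')+\beta(y,u)|^2-4\langle\beta(x,u),\beta(y,u')\rangle\ge\langle\beta(u,u),\beta(y,y)\rangle. \tag{3.2}$$

**Lemma 3.1.** *Let $C$ be an endomorphism and $Q$ a quadratic form of a Euclidean space, with $|u'+Cu|^2-4\langle u,Cu'\rangle\ge Q(u)$ for all $u,u'$. Then $\operatorname{tr}Q\le-2|C-C^T|^2$. If $C$ is symmetric, then $Q\le0$.*

*Proof.* The choice $u'=2C^Tu-Cu$ gives $Q(u)\le4\langle Cu-C^Tu,C^Tu\rangle$. Both claims follow. ∎

**Lemma 3.2.** *Let $b:L\times U\to V$ be bilinear, with $|b(x,u')+b(y,u)|^2\ge4\langle b(x,u),b(y,u')\rangle$ for all $x,y\in L$ and $u,u'\in U$. (This condition is symmetric in $L$ and $U$.)*

*(i) If $b(\cdot,u_0)$ has maximal rank and $b(x,u_0)=0$, then $b(x,\cdot)=0$.*

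*(ii) If some $b(x_0,\cdot)$ is onto, then $b(x,u)=\sum\lambda_i(x)\mu_i(u)e_i$, where the $e_i$ are an orthonormal basis, the $\mu_i$ are linearly independent, and $\lambda_i(x_0)=1$.*

*(iii) If $L,U\neq0$ and $b(x,u)\ne0$ whenever $x,u\ne0$, then $\dim V\ge\dim L+\dim U-1$.*

*Proof.* (i) By maximality of the rank, for each $u$ there is $y$ with $b(x,u)=b(y,u_0)$. Taking $u'=tu_0$ gives $|b(y,u)|^2\ge4t|b(x,u)|^2$ for all $t$.

(ii) By (i) we may assume that $U=V$ and $b(x_0,\cdot)=\mathrm{id}$. By Lemma 3.1 every $C_y=b(y,\cdot)$ is symmetric. Replacing $x_0$ by a nearby $x$ shows that $C_yC_x^{-1}$ is symmetric too. So the $C_y$ commute, and we diagonalize them.

(iii) Otherwise $b$ has a complex zero $(x+iy,u+iu')$ with both entries non-zero. After multiplying by scalars, $x$ and $u$ are non-zero. Then $b(x,u)=b(y,u')$ and $b(x,u')+b(y,u)=0$, so the inequality gives $b(x,u)=0$. ∎

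We record three consequences.

**(O)** If $\dim E>p$, there is a non-zero asymptotic vector. This is Otsuki's lemma: for a complex zero $x+iy$ of $\beta$ we have $\kappa(x,y)=-|\beta(x,x)|^2=-|\beta(y,y)|^2$.

**(L)** Let $x$ and $y\in\ker\beta_x$ be asymptotic, with $\beta(y,\ker\beta_x)=(\operatorname{im}\beta_x)^\perp$. Then $x+ty$ is full for small $t\ne0$.

**(D)** Let $\beta$ be non-degenerate and $\beta(\mathcal A,\mathcal A)=0$. Suppose that $\beta(\mathcal A,E)\subset\operatorname{im}\beta_{x}$ for some $x\in\mathcal A$. By (3.2) and Lemma 3.2(ii),
$$\beta(y,u)=\sum\lambda_i(y)\mu_i(u)e_i\qquad(y\in\mathcal A,\ u\in E).$$
The $\lambda_i$ span $\mathcal A^*$, and the rank of $y$ is the number of non-zero $\lambda_i(y)$. We denote by $u_i$ vectors dual to the $\mu_i$.

### a). Reduction

Let $\beta$ be non-degenerate, and let $x\ne0$ be an asymptotic vector of minimal rank $\rho$. Put $E_0=\ker\beta_x$. Let $N\ni x$ be the null space of $\beta|_{E_0}$, and $\nu=\dim N$. Let $V_0$ be the span of $\beta(E_0,E_0)$, and let $V_1=V_0^\perp$ have dimension $p_1$. The *reduced form* on $E_0/N$, with target $V_0$, is non-degenerate. Call its defect $d_0$.

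By minimality, every non-zero vector of $N$ has kernel exactly $E_0$, and by (3.1) its image lies in $V_1$. So Lemma 3.2(iii) applies to $N\times E/E_0\to V_1$, and
$$d=d_0+2p_1-\rho-\nu,\qquad p_1\ge\rho+\nu-1. \tag{3.3}$$

Suppose that $\rho=1$, say $\beta_x=\mu e$ with $|e|=1$. By (3.1), $A_e$ vanishes on $\ker\mu$. Therefore, as quadratic maps,
$$\beta=2\lambda\mu\,e+\beta', \tag{3.4}$$
where $\lambda(x)=1$ and $\beta'$ is the restriction of $\beta$ to $\ker\lambda\cong E/\mathbb Rx$, with target $e^\perp$. If $\beta'$ has a null vector $u\neq0$, then $\mu(u)\ne0$, and $x,u$ span a hyperbolic direct summand of $\beta$. Hence, if $\beta$ has no hyperbolic summand, then $\beta'$ is non-degenerate of defect $d-1$, and $\mu$ is non-zero on each hyperbolic summand of $\beta'$.

**Lemma 3.3** ([Fl], [FZ]). *A non-degenerate form has $d\ge0$. If $d=0$, it is a direct sum of hyperbolic planes.*

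*Proof.* The inequality follows by induction from (O) and (3.3). If $d=0$ and $p>0$, then $\rho=1$, and (3.4) splits off a hyperbolic plane. ∎

**Lemma 3.4.** *Let $\beta$ be non-degenerate, with $d=1$ and no hyperbolic summand. Then $\beta$ is a square or has a full vector. If $p\ge3$, the full vectors span $E$.*

*Proof.* If there is no non-zero asymptotic vector, then $p=1$ by (O).

Let $\rho=1$. Then $\beta'$ is a sum of $p-1$ hyperbolic planes. Any full vector $y$ of $\beta'$ with $\mu(y)\ne0$ is full for $\beta$, and such vectors span $\ker\lambda$. If $p\ge3$, choose in each plane an asymptotic line on which $\mu\ne0$. Choose $y$ in the sum of these lines with all components non-zero and $\mu(y)=0$. Then $x+y$ is full.

Let $\rho\ge2$. By (3.3), $\rho=p_1=2$ and $d_0=0$. By (L), the kernel of every asymptotic vector of rank $2$ is spanned by full vectors. Apply (D) to the kernel $\mathcal A$ of a full vector, which has dimension $p-1$. No vector of $\mathcal A$ has rank one, so any $p-1$ of the $\lambda_i$ are independent. Hence each $\ker\mu_i\cap\ker\mu_j$, $i\ne j$, is the kernel of an asymptotic vector of rank $2$. For $p\ge3$ these subspaces span $E$. ∎

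### b). Defect at most two

**Proposition 3.5.** *Let $\beta$ be non-degenerate, with $p\ge4$ and $d\le2$. Then one of the following holds.*

*(a) $\beta$ has a hyperbolic summand.*

*(b) There are a unit vector $e$ with $A_e\ne0$ and an asymptotic vector $x$ such that $\operatorname{im}\beta_x=e^\perp$ and $E=\ker\beta_x+\ker A_e$.*

*(c) $p=4$, and there are asymptotic vectors $x_1,x_2$ whose images $V_1,V_2$ are orthogonal planes. For $\{i,j\}=\{1,2\}$, the restriction of $\beta$ to $\ker\beta_{x_i}$ spans $V_j$ and has null space $\mathbb Rx_i$.*

*Proof.* **Case (i). There is a full vector.** Apply (D) to its kernel $\mathcal A$, which has dimension $p-d\ge p-2$. If every $\lambda_i$ is proportional to another one, then $p-2\le p/2$. So $p=4$, the $\lambda_i$ form two pairs, and (c) holds.

Otherwise, after renumbering, there is $x\in\mathcal A$ on which only $\lambda_1$ vanishes. Put $e=e_1$. On $\ker\beta_x=\mathcal A+\mathbb Ru_1$ the form $A_e$ has signature $(1,1)$, and its null space $\ker\lambda_1$ lies in $\ker A_e$. So $\ker\beta_x$ has an $A_e$-orthogonal complement $U$, which we identify with $e^\perp$ by $\beta_x$. For $y\in\ker\beta_x$ and $C_y=\beta_y|_U$, inequality (3.2) reads
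$$|u'+C_yu|^2-4\langle u,C_yu'\rangle\ge A_e(y,y)A_e(u,u). \tag{3.5}$$
By Lemma 3.1, $C_y$ is symmetric when $y$ is asymptotic, and hence by linearity for all $y$. Since $A_e(y,y)$ takes both signs, the same lemma gives $A_e|_U=0$. So (b) holds.

From now on assume that there is no full vector and no hyperbolic summand. Then $d=2$ by Lemmas 3.3 and 3.4. Using (O), choose $x$ as in a), with $p_1$ minimal among asymptotic vectors of minimal rank.

**Case (ii). $\rho=1$.** In (3.4), write $\beta'$ as a sum of hyperbolic planes and a form $\beta''$ as in Lemma 3.4. Suppose that $\beta''$ is not a square. Either there is a hyperbolic plane, or $\beta''$ has a target of dimension at least $3$. In both cases $\beta'$ has a full vector $y$ with $\mu(y)\ne0$. This vector is full for $\beta$, a contradiction.

So $\beta''$ is a square, with target $\mathbb Re_0$. Take a full vector $y$ of the sum of the hyperbolic planes, with $\mu(y)\ne0$. Then (b) holds for $e_0$ and $y$.

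If $\rho\ge2$, then (3.3) leaves the following two cases.

**Case (iii). $\rho=\nu=2$, $p_1=3$, $d_0=0$.** Since $p\ge4$, the reduced form contains a hyperbolic plane, with target $\mathbb Re$ say. Let $y\in E_0$ represent a non-zero asymptotic vector of this plane. By (3.1), $\operatorname{im}\beta_y\subset V_1\oplus\mathbb Re$.

Put $U=\ker A_e(y,\cdot)$. Then $\beta$ maps $(N+\mathbb Ry)\times U$ to $V_1$. No non-zero vector of the first factor annihilates $U$, since $\rho=2$. By Lemma 3.2(i) and (ii), this map has the form $\sum_{i=1}^3\lambda_i\mu_ie_i$, with the $\lambda_i$ a basis of $(N+\mathbb Ry)^*$. The $\mu_i$ are pairwise independent, since $N$ contains no vector of rank one.

The vector $x_1$ dual to $\lambda_1$ is asymptotic of rank $2$. The values of $\beta$ on $\ker\beta_{x_1}$ span $e_2$, $e_3$ and $V_0\cap e^\perp$. So $x_1$ has $p_1=2$, contrary to the choice of $x$.

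**Case (iv). $\nu=1$, $p_1=\rho\ge2$.** By (L), the reduced form has no full vector. So $\rho=2$, and the reduced form is the sum of a square and $p-3$ hyperbolic planes. Let $y_0$ represent a vector of the square, with $\beta(y_0,y_0)=e$ a unit vector. Let $\mathcal A$ be spanned by $x$ and one asymptotic vector from each plane.

By (3.1), $\beta(\mathcal A,E)\subset e^\perp$. As in (L), some $x'\in\mathcal A$ has image $e^\perp$, and its kernel is $\mathcal A+\mathbb Ry_0$. Apply (D) to $x'$. Any $p-2\ge2$ of the $p-1$ forms $\lambda_i$ are independent, because $\rho=2$. Choose the $u_i$ with $A_e(u_i,y_0)=0$, and let $U$ be their span.

Suppose that $A_e(u_i,u_i)<0$. Choose $x''\in\mathcal A$ on which only $\lambda_i$ vanishes. For suitable $c\ne0$ and $z\in\mathcal A$, the vector $y=u_i+cy_0+z$ is asymptotic. It lies in $\ker\beta_{x''}$ and maps this kernel onto the span of $e_i$ and $e$. By (L) there is a full vector, a contradiction.

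So $\operatorname{tr}A_e|_U\ge0$. Now (3.5), for $x'$ and $y_0$, and Lemma 3.1 give $A_e|_U=0$. So (b) holds. ∎

## 4. Local structure of the orbit space

We return to the torus action. Let $M_1\subset M_0$ be the open set where $\beta$ is non-degenerate.

**Lemma 4.1.** *Let $U\subset M$ be a non-empty open set. Suppose that no non-zero $X\in\mathfrak t$ is parallel on a non-empty open subset of $U$. Then $d\ge0$. If $d\le2$, then $M_1\cap U$ is dense in $U$.*

*Proof.* At each point put $\mathcal K=\{X\in\mathfrak t:\nabla_YX=0\text{ for all }Y\in\mathfrak t\}$ and $\mathcal K_0=\{X\in\mathfrak t:J_X=0\}$. Work on an open subset of $U\cap M_0$ where both have constant dimension.

For a section $X$ of $\mathcal K$ we have $dG(X,\cdot)=0$. Differentiating shows that $\nabla^2\langle X,Y\rangle=0$ at any point where $X,Y\in\mathcal K$. By (1.1),
$$\langle R(v,X)Y,u\rangle=\langle J_Xu,J_Yv\rangle\qquad(X,Y\in\mathcal K). \tag{4.1}$$
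For a section $X$ of $\mathcal K_0$ this gives $K(X,\cdot)=0$, hence $R(X,\cdot)=0$. Differentiating $J_X=0$ now shows that the derivatives of the section lie in $\mathcal K_0$. So $\mathcal K_0$ is locally constant, and by hypothesis it is zero.

If $\mathcal K=0$, then $d\ge0$ by Lemma 3.3. It remains to show that $\mathcal K\ne0$ implies $d\ge3$.

Let $W\subset V$ be the span of the images of the $J_X$, $X\in\mathcal K$, and let $r=\dim W\ge2$. For $X\in\mathcal K$ and $Y\in\mathfrak t$ we have $K(X,Y)=0$. Hence $0=R(X,Y)Y=J_X\nabla_YY$. So $\beta$ takes values in $W^\perp$, and $k-\dim\mathcal K\le2(p-r)$.

For $X,Y\in\mathcal K$, formulas (1.1) and (4.1) show that the coefficient of $t^2$ in $K(X+tu,Y+tv)$ is
$$|J_Xv+J_Yu|^2-4\langle J_Xu,J_Yv\rangle.$$
It is non-negative. By Lemma 3.2(i), for some $u\in W$ the map $X\mapsto J_Xu$ embeds $\mathcal K$ in $W\cap u^\perp$. Thus $k\le2(p-r)+r-1\le2p-3$. ∎

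**Lemma 4.2.** *Over an open subset of $B$, let $E_1\subset E$ and $V_1\subset V$ be smooth subbundles. Suppose that $\beta(E_1,E)\subset V_1$ and that $a_xV_1^\perp=0$ for $x\in E_1$. Suppose also that at each point some asymptotic $x_0\in E_1$ satisfies $\beta(x_0,E_1)=V_1$. Then $V_1$ is parallel.*

*Proof.* For sections $x$ of $E_1$ and $v$ of $V_1^\perp$, differentiating $\langle\beta(x,x),v\rangle=0$ gives
$$S(u,v;x,x)=-\langle\beta(x,x),\nabla_uv\rangle.$$
Put $z=\nabla_vv$. By (1.4), $A_z\le0$ on $E_1$. Since $A_z(x_0,x_0)=0$, we get $A_z(x_0,E_1)=0$, that is, $z\perp V_1$. So the non-negative quadratic form $S(\cdot,\cdot;x,x)+|a_x\cdot|^2$ vanishes at $v$. Hence $S(u,v;x,x)=0$ for all $u$, and $\nabla_uv\perp V_1$. ∎

Let $\mathcal W\subset M_0$ be the open set where the space $\{a_x:x\in E\}$ has dimension at least $3$ and no common kernel. For the rest of this section assume $p\ge4$ and $d\le2$.

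**Proposition 4.3.** *Near each point of a dense open subset of $M_1$, one of the following holds.*

*(i) $B$ has a parallel vector field $e$ with $dH(e)\ne0$.*

*(ii) $B$ is a product of two surfaces.*

*(iii) The values of $\beta$ span a hyperplane, and the point lies in $\mathcal W$.*

*In cases (i) and (ii) the point does not lie in $\mathcal W$.*

*Proof.* The last claim follows from (1.2).

The vectors and subspaces used below can be chosen as semialgebraic functions of $(\beta,a)$, written in an orthonormal frame. Such functions are smooth on the strata of a finite stratification. Near each point of a dense open set, $(\beta,a)$ stays in one stratum. We may therefore assume that the same case of Proposition 3.5 holds throughout, with smooth data of constant rank.

*Case (a).* Let $E_1$ be a hyperbolic summand with target $\mathbb Re$. For $x\in E_1$ and $y$ in the complementary summand, $\kappa(x,y)=0$. So $a_x\beta(y,y)=0$ by (1.4). If $\beta$ spans $V$, then $a_x=0$, and Lemma 4.2 gives (i).

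Otherwise, by Lemma 3.3, $\beta$ is a sum of $p-1$ hyperbolic planes $E_i$ with targets $\mathbb Re_i$. Let $w$ be a unit vector orthogonal to all $e_i$. For $x\in E_i$, the same argument shows that $a_x$ is a multiple of $e_i\wedge w$. If $a$ vanishes on some $E_i$, Lemma 4.2 gives (i). If not, (iii) holds.

*Case (b).* Put $E_1=\ker A_e$. By Lemma 4.2 with $V_1=e^\perp$, it suffices to prove that $a_ue=0$ for $u\in E_1$.

Choose $y\in\ker\beta_x$ with $\beta(y,y)=\pm e$, and write $\bar u=\beta(x,u)$. For $u\in E_1$ we have $\beta(y,u)=C\bar u$, where $C$ is an endomorphism of $e^\perp$. It is symmetric by (3.2) and Lemma 3.1.

Given $u\in E_1$, choose $u'\in E_1$ with $\bar u'=C\bar u$. Put $x_t=x+tu$ and $y_t=y+tu'$. Then $\kappa(x_t,y_t)=O(t^3)$. By (1.4), the derivatives of $Z(x_t,y_t)$ and $Z(y_t,x_t)$ vanish at $t=0$. This says that
$$a_y\bar u=a_xC\bar u,\qquad a_u\beta(y,y)=2(a_y-a_xC)C\bar u.$$
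The first identity holds for all $\bar u\in e^\perp$, so the second gives $a_ue=0$.

*Case (c).* Let $x=x_1$, and let $u,v$ be sections of $V_2$. By (1.4), $a_xV_2=0$. Differentiating $\beta(x,x)=0$ gives $S(\cdot,v;x,x)=0$, and then, by the symmetry of $S$, $\beta(x,\partial_ux)=0$. The last inequality in (1.4), read as a quadratic form on $E$, yields $S(v,v;x,\cdot)=0$. By polarization, $S(u,v;x,\cdot)=0$.

Differentiating $\langle\beta(x,y),v\rangle=0$ along $u$ now gives
$$\langle\beta(\partial_ux,y),v\rangle+\langle\beta(x,y),\nabla_uv\rangle=0\qquad(y\in E).$$
Taking $y\in\ker\beta_x$ shows that $\partial_ux\in\mathbb Rx$. Then the first term vanishes for all $y$, so $\nabla_uv\in V_2$. Thus $V_2$, and likewise $V_1$, is integrable with totally geodesic leaves. This gives (ii). ∎

**Lemma 4.4.** *Near each point of $M_1\cap\mathcal W$ there are a parallel field $P\ne0$ and an element $g\in T$ with the following properties: $\exp_zP=gz$, and $R(\cdot,\dot\sigma)\dot\sigma=0$ along the geodesics $\sigma$ tangent to $P$.*

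*Proof.* By Proposition 4.3, continuity and Lemma 3.3, the values of $\beta$ span a hyperplane $w^\perp$ at every point of $M_1\cap\mathcal W$. Locally $w$ is a smooth unit field on $B$. Put $z=\nabla_ww$. Then $S(w,w;x,x)=-\langle\beta(x,x),z\rangle$. By (1.3),
$$\hat\beta((x,s),(y,t))=\beta(x,y)+t\,a_xw+s\,a_yw+st\,z$$
is a form on $E\oplus\mathbb R$ with target $w^\perp$.

By Lemma 3.3, $\hat\beta$ has a null vector $(y,1)$. The unit vector $P$ in the direction of $w+Hy$ satisfies $J_XP=0$ and $K(X,P)=0$ for all $X\in\mathfrak t$. It spans $\bigcap_X\ker J_X$. So locally it is a smooth invariant field, and $\nabla_XP=\nabla_PX=0$. Differentiating $J_XP=0$ gives
$$J_X\nabla_uP=-R(u,X)P. \tag{4.2}$$

For $u=P$ we get $\nabla_PP=0$. For $u=Y\in\mathfrak t$ we get $R(Y,X)P=0$. Together with $R(P,X)X=0$ and the Bianchi identity, this gives $R(P,X)Y=0$. Pairing (4.2) with $Y$ now shows that $\nabla_uP\perp\nabla_XY$.

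So the image of $\nabla P$ lies in the span of $P$ and the orbit directions, where $\nabla P$ vanishes. Hence $(\nabla P)^2=0$ and $\operatorname{div}P=0$, so that
$$\operatorname{Ric}(P,P)=-P(\operatorname{div}P)-\operatorname{tr}(\nabla P)^2=0.$$
Thus $R(P,\cdot)=0$, and (4.2) shows that $P$ is parallel.

Let $\sigma$ be a geodesic tangent to $P$. All $X$ and $J_X$ are parallel along $\sigma$. So $\sigma$ stays for all time in a compact subset of $M_1\cap\mathcal W$. On $M_1\cap\mathcal W$ the map $H$ has constant rank $p-1$, and $T\cdot\sigma(\mathbb R)$ is a component of one of its level sets. This component is therefore compact.

It follows that $\dot\sigma(\tau)=dg\,\dot\sigma(0)$ for some $\tau>0$ and $g\in T$. The local isometry $g^{-1}\circ\exp(\tau P)$ fixes $\sigma(0)$. There it fixes $P$, the orbit directions and the values of $\beta$. So it is the identity, and we replace $P$ by $\tau P$. ∎

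## 5. Parallel fields and convex sets

### a). Convexity

We consider two situations.

(K) $X$ is a Killing field, possibly only locally defined. Let $\Omega=\Omega_X$ be the interior of $\{\nabla X=0\}$, and let $\mathcal E=\frac12|X|^2$.

(I) $g$ is an element of $T$. Let $M_g\subset TM$ be the set of $v\in T_zM$ such that $\exp_zv=gz$ and $d\exp_z$ is invertible at $v$. It is $T$-invariant and projects to $M$ by a local diffeomorphism. We give it the induced metric, and denote its tautological vector field by $P$. Let $\Omega$ be the interior of the set where $\nabla P=0$ and $R(\cdot,\dot\sigma)\dot\sigma=0$ along $\sigma(s)=\exp(sP)$, $0\le s\le1$. Let $\mathcal E=\frac12|P|^2$.

The next lemma is a variant of Rauch's second comparison theorem.

**Lemma 5.1.** *Each point of $\bar\Omega$ is the center of a convex ball with the following property. If a segment $\gamma:[0,t]\to{}$(ball) starts in $\Omega$, then $(\mathcal E\circ\gamma)'(t)\le0$. If moreover $d\mathcal E=0$ at $\gamma(t)$, then $\gamma[0,t)\subset\Omega$. In situation (K) the ball does not depend on $X$.*

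*Proof.* Let $\gamma$ have unit speed. We write $c$ for local constants.

In situation (K), $X$ is a Jacobi field along $\gamma$ with $X'(0)=0$. Put $\chi=K(X,\gamma')$. The Jacobi operator is non-negative, so $|X''|^2\le c\chi$. Hence $|X'(t)|^2\le ct\int_0^t\chi$, while $\mathcal E''=|X'|^2-\chi$.

In situation (I), let $\sigma_t$ be the geodesic from $\gamma(t)$ to $g\gamma(t)$ given by $P$, and let $Y=\partial_t\sigma_t$. Put $\chi(t)=\int_0^1K(Y,\dot\sigma_t)\,ds$. The second variation formula reads
$$\mathcal E''=\int_0^1|\nabla_sY|^2ds-\chi.$$
On a small ball the Jacobi operators along the $\sigma_t$ have norm at most $\frac14$. Let $\Pi_s$ be parallel transport along $\sigma_t$, and let $m(t)=|Y(1)-\Pi_1Y(0)|$. The Poincaré inequality gives
$$\int|\nabla_sY|^2\le m^2+\int|\nabla_s^2Y|^2\le m^2+\tfrac14\chi.$$
Both $Y(0)$ and $Y(1)$ are parallel in $t$, and $|R(Y,\dot\sigma)Y|^2\le cK(Y,\dot\sigma)$. Therefore
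$$m'\le\int|R(Y,\dot\sigma)\Pi_sY(0)|\,ds\le c\sqrt\chi+c\int|\nabla_sY|\le c(m+\sqrt\chi).$$
Since $m(0)=0$, we obtain $m(t)^2\le ct\int_0^t\chi$.

In both situations it follows that $\mathcal E'(t)\le-\frac12\int_0^t\chi$ on a small ball. If $\mathcal E'(t)=0$, then $\chi\equiv0$, and the field $X$, respectively $P$, is parallel along $\gamma$. In (I), $Y$ is then also parallel along each $\sigma_t$.

Suppose that $d\mathcal E=0$ at $\gamma(t)$. Join this point to all points of a small ball $U\subset\Omega$ about $\gamma(0)$. On the resulting open cone $\mathcal E$ is constant, so $d\mathcal E=0$ there. Now join any point of the cone to all points of $U$. The equality statements hold at that point for an open set of directions, and so by linearity for all directions. Thus the cone lies in $\Omega$. ∎

**Lemma 5.2.** *Let $L$ be a two-dimensional space of commuting Killing fields near a point $q$. Suppose that all of them are parallel on a small open ball having $q$ on its boundary. Then some non-zero $X\in L$ is parallel near $q$.*

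*Proof.* Suppose not. Extend the radius through $q$ by a distance $\varepsilon$, reaching a point $q'$ with velocity $e$. By Lemma 5.1, for each non-zero $X\in L$ the vector $\nabla_XX=-\nabla\mathcal E$ is non-zero at $q'$. Moreover it has non-negative inner product with the final velocity of every segment from the ball to $q'$.

Given $\theta>0$, for small $\varepsilon$ these velocities include all unit vectors within angle $\pi/2-\theta$ of $e$. So $\nabla_XX$ makes an angle at most $\theta$ with $e$.

Choose $X,Y\in L$ orthonormal for the positive definite form $\langle\nabla_XY,e\rangle$. Polarization gives $|\nabla_XY|\le\tan\theta$. Then
$$K(X,Y)=|\nabla_XY|^2-\langle\nabla_XX,\nabla_YY\rangle\le2\tan^2\theta-1,$$
which is negative for small $\theta$. ∎

### b). Convex domains

A *convex domain* is the closure $C$ of a component of $\Omega$, either in situation (K) with $0\ne X\in\mathfrak t$, or in situation (I) with $P\ne0$.

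Such a set is compact. In (I) this holds because $|P|$ is constant, and limit geodesics have vanishing Jacobi operator and hence no conjugate points. It is locally convex by Lemma 5.1. It is invariant under $T$ and under the flow of its parallel field; in (I), use $\sigma(s+1)=g\sigma(s)$. Its boundary is non-empty, since otherwise $C=M$ would carry a parallel field.

Let $\Sigma$ be the soul of $C$, of codimension $r\ge1$. Lines in the universal cover of $\Sigma$ are lines in the universal cover of $C$. By the splitting theorem for Alexandrov spaces, the parallel fields of $\Sigma$ extend to parallel fields on $C$ whose flows preserve $C$. Call this space $\mathcal P(C)$. It contains every parallel field whose flow preserves $C$, so it is non-zero.

Put $\mathcal N(C)=\mathfrak t\cap\mathcal P(C)$. The abelian algebra $\mathfrak t+\mathcal P(C)$ generates a torus $\hat T$ of isometries of $C$. Let $s\le r/2$ be the dimension of the kernel of the $\hat T$-action on $\Sigma$.

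**Lemma 5.3.** *If some non-zero $X\in\mathfrak t$ is parallel near a point, then this point lies in a convex domain $C$ of type (K) with $\dim\mathcal N(C)=1$.*

*Proof.* Among the domains of type (K) with the point in their interior, choose $C$ with $\dim\mathcal N(C)$ minimal. Let $X$ be its defining field, and let $q$ be a nearest boundary point. If $\dim\mathcal N(C)\ge2$, Lemma 5.2 gives a non-zero field in $\mathcal N(C)$ which is parallel near $q$. Its domain $C'$ contains $C$, and $X\notin\mathcal N(C')$. This contradicts minimality. ∎

For the rest of this section we assume Theorem A, and hence Theorems 0.1 and B, in dimensions less than $n$.

**Lemma 5.4.** *Let $C$ be a convex domain with $\dim\mathcal N(C)\le1$. Then $d\ge0$. Suppose in addition that $d\le2$, $p\ge4$ and there is no facet. Then*
$$\dim\mathcal N(C)=1,\qquad \dim\mathcal P(C)=2,\qquad\dim\hat T=k+1,\qquad r=2,\qquad s=1,$$
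*and $\bar\Sigma$ is $(S^3)^{p-2}$, on which $\hat{\mathfrak t}$ induces the standard action.*

*Proof.* Let $m_0=\dim\mathcal N(C)$ and $m=\dim\mathcal P(C)=m_0+j$. Theorem 1.3(i) and (A1) for $\bar\Sigma$ give
$$k+j-s\le\dim\hat T-s\le\tfrac23(n-r-m)+m.$$
That is,
$$d\ge2j-m_0+(2r-3s). \tag{5.1}$$
Since $2r-3s\ge1$, we get $d\ge0$.

Now make the additional assumptions, and suppose that $j=0$. Then $\hat T=T$, $m=1$ and $2r-3s\le3$. If $r\ge2$, this forces $s=\lfloor r/2\rfloor$. The kernel then acts on the normal space of $\Sigma$ as a maximal torus of $SO(r)$, which gives a facet. If $r=1$, then $\mathfrak t|_\Sigma=\bar{\mathfrak t}\oplus\mathcal P(C)$, and $\bar{\mathfrak t}$ has defect at most $d-1$ on $\bar\Sigma$. By (A2) it has a facet, and this gives a facet in $M$. Both are excluded.

So $j\ge1$. Then (5.1) forces $j=m_0=1$, $r=2$ and $s=1$, with equality throughout. In particular the action on $\bar\Sigma$ has defect $0$, and Theorem B identifies it. ∎

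**Lemma 5.5.** *Assume $d\le2$, $p\ge4$ and that there is no facet. Let $C$ be a domain of type (K) with $\dim\mathcal N(C)=1$.*

*(i) On a dense open subset of $C$, the algebra $\hat{\mathfrak t}$ projects onto a line $\mathbb Rw\subset V$, and every $a_x$ lies in $w\wedge V$.*

*(ii) Some point $q\in\partial C\cap\mathcal W$ lies on the boundary of a ball contained in $C$.*

*Proof.* Put $c=p-1=\dim C/\hat T$. Let $\rho_1\in\hat{\mathfrak t}$ generate the circle fixing $\Sigma$. At a generic point of each of the $2(c-1)$ facets of $\bar\Sigma$, the $\hat T$-isotropy has rank two and acts on $\mathbb C^2$. This yields fields $\rho_i^\pm\in\hat{\mathfrak t}$, $2\le i\le c$, with zero sets of codimension two in $C$. The fields $\rho_1,\rho_i^\pm$ are linearly independent. None of them lies in $\mathfrak t$, because $T$ has no facet.

These zero sets and $\partial C$ give $2c$ boundary strata of $C/\hat T$. By Theorem 1.4, $C/\hat T$ is a box $\prod[0,\ell_i]$, with coordinates $t_i$ and coordinate fields $e_i$. We may assume that $\Sigma=\{t_1=0\}$ and $\partial C=\{t_1=\ell_1\}$, and that $\rho_i^\pm$ vanish on the two faces normal to $e_i$.

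Let $\hat H$ and $\hat F$ denote the data of the $\hat T$-action. By (1.2), $\hat F=0$.

Let $i\ge2$, and let $x\in\hat{\mathfrak t}^*$ annihilate $\rho_i^\pm$. Along a horizontal geodesic in the direction $e_i$, the function $\hat H(x,x)$ extends smoothly across the faces and is periodic. By (1.5), $(\partial_i\hat H)x=0$.

Next, the sets $\{t_1\le t\}$ are convex, so $\partial_1\hat H\le0$. If $x(\rho_1)=0$, then $\hat H(x,x)$ is even and convex in $t_1$, hence non-decreasing. So $\partial_1\hat H$ is a multiple of $\rho_1\otimes\rho_1$.

Thus the tensors $\partial_i\hat H$ are supported on independent subspaces of $\hat{\mathfrak t}$, and all mixed partial derivatives vanish. We may write
$$\partial_i\hat H=Q_i(t_i),\qquad Q_1=-\lambda(t_1)\,\rho_1\otimes\rho_1,\quad\lambda\ge0.$$

Let $\zeta\in\hat{\mathfrak t}^*$ have kernel $\mathfrak t$. Then $V$ is spanned by the $e_i$ and the unit vector $w$ in the direction of $\hat H\zeta$. For $X=\hat Hx$,
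$$\langle J_Xe_i,e_j\rangle=0,\qquad\langle J_Xe_i,\hat H\zeta\rangle=-\tfrac12Q_i(x,\zeta).$$
Since $\hat{\mathfrak t}=\mathfrak t+\mathcal P(C)$, the algebras $\mathfrak t$ and $\hat{\mathfrak t}$ give the same endomorphisms $J_X$. Hence the $a_x$ span exactly those $e_i\wedge w$ for which $Q_i\zeta\ne0$. This proves (i).

For $i\ge2$ the function $\hat H(\zeta,\zeta)$ tends to infinity at both faces normal to $e_i$. So $Q_i\zeta\neq0$ for some interior value of $t_i$. Since $\zeta(\rho_1)\neq0$, statement (ii) follows if $\lambda(\ell_1)>0$.

Suppose that $\lambda(\ell_1)=0$. The second fundamental form of $\{t_1=t\}$ is $\frac12\lambda(t)\,\rho_1^\flat\otimes\rho_1^\flat$. So $\partial C$ is a connected totally geodesic hypersurface, and $D=\overline{M\setminus C}$ is convex. The soul of $D$ has codimension at least two, since $M$ contains no one-sided hypersurface. Hence $b_1(\partial C)\le b_1(D)+1$. On the other hand, the Mayer–Vietoris sequence and $b_1(M)=0$ give
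$$b_1(\partial C)\ge b_1(C)+b_1(D)=2+b_1(D).$$
This is a contradiction. ∎

## 6. Proof of Theorem A

We use induction on $n$.

*Proof of (A1).* If no non-zero field in $\mathfrak t$ is parallel on a non-empty open set, apply Lemma 4.1. Otherwise apply Lemmas 5.3 and 5.4. ∎

*Proof of (A2).* An isotropy-maximal action has a facet, by the slice representation. So by Theorem 1.1(ii) we may assume that $n\ge10$, and hence $p\ge4$. Suppose that there is no facet. By Lemma 5.4,
$$\text{no convex domain }C\text{ has }\mathcal N(C)=0. \tag{6.1}$$

**Step 1. $M_1\cap\mathcal W$ is empty.** Otherwise Lemma 4.4 gives a convex domain of type (I) lying over a point of $M_1$. No non-zero field in $\mathfrak t$ is parallel near such a point. This contradicts (6.1).

**Step 2. No non-zero field in $\mathfrak t$ is parallel on a non-empty open set.**

We first construct an additional local Killing field on $\mathcal W$. By Step 1 and Lemmas 4.1 and 5.3, a dense open subset of $\mathcal W$ is covered by domains as in Lemma 5.5. By continuity, at every point of $\mathcal W$ the $a_x$ lie in $w\wedge V$ for some unit vector $w$. They have no common kernel, so they fill this space. Hence $\pm w$ is unique and smooth.

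Put $\omega=-(\nabla_ww)^\flat$ on $B$. A positive multiple of $w$ is locally a Killing field preserving $H$ and $F$ if and only if
$$d\omega=0,\qquad \mathcal L_wg_B+\omega\otimes w^\flat+w^\flat\otimes\omega=0,\qquad dH(w)=0,\qquad d\iota_wF+\omega\wedge\iota_wF=0.$$
These equations hold on the dense subset, and hence on all of $\mathcal W$. Such a field lifts locally to a Killing field of $M$ commuting with $\mathfrak t$, unique up to scale and elements of $\mathfrak t$. So $\mathcal W$ carries a locally constant sheaf of $(k+1)$-dimensional abelian algebras of Killing fields. On each of the above domains this sheaf agrees with $\hat{\mathfrak t}$.

Now suppose that the claim is false. Take $C$ as in Lemma 5.3, with $\mathcal N(C)=\mathbb RX$, and take $q$ as in Lemma 5.5(ii). The two-dimensional space $\mathcal P(C)$ extends to a space of commuting Killing fields near $q$. By Lemma 5.2, some non-zero $P\in\mathcal P(C)$ is parallel near $q$. Since $X$ is not parallel near $q$, we have $P\notin\mathfrak t$.

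The group $\hat T/T$ is a circle. So, after scaling $P$, its time-one flow on $C$ is an element $g\in T$. The flow line of $P$ through $q$ stays in $\mathcal W$, so the Killing field $P$ continues along it. Its flow is therefore defined up to time one on a ball about $q$. At time one the flow agrees with $g$ on an open subset of the ball, and hence on the whole ball.

Thus $P$ determines a convex domain $C'$ of type (I) which lies over $C$ and over a neighborhood of $q$. Then $\mathcal N(C')\subset\mathbb RX$ and $X\notin\mathcal N(C')$. This contradicts (6.1).

By Step 2 and Lemma 4.1, $M_1$ is dense in $M$. By Step 1, case (i) or (ii) of Proposition 4.3 therefore holds on a dense open set.

Let $B^*$ be the manifold of principal orbits. Call a point of $B^*$ *split* if its tangent space is the orthogonal sum of two planes, such that each $\nabla^jR^B$, $j\ge0$, is the sum of a tensor on one plane and a tensor on the other. This is a closed condition.

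**Step 3. Every point of $B^*$ is split. In particular $p=4$.**

Suppose that the open set $O$ of non-split points is non-empty. At each point, let $\mathcal D$ be the space of vectors whose contraction with every slot of every $\nabla^jR^B$ vanishes. Let $O'\subset O$ be the open set where $\dim\mathcal D$ is minimal. On $O'$ the distribution $\mathcal D$ is smooth, and differentiating its defining equations shows that it is parallel. By Proposition 4.3(i), $dH|_{\mathcal D}\ne0$ on a dense open subset of $O'$.

Along a geodesic tangent to $\mathcal D$ all $\nabla^jR^B$ are parallel. So such a geodesic stays in $O'$, tangent to $\mathcal D$, as long as it stays in $B^*$. Locally $\mathcal D$ is tangent to a Euclidean factor, so the geodesic flow on its unit sphere bundle preserves volume.

There are no facets, and $T$ preserves the orientation. Hence the non-principal strata of $M/T$ have codimension at least two, and their $\varepsilon$-neighborhood has volume $O(\varepsilon^2)$. Divide a bounded time interval into pieces of length $\varepsilon$. The vectors whose geodesics leave $B^*$ during this interval then have total measure $O(\varepsilon)$. So almost every geodesic tangent to $\mathcal D$ is defined on all of $\mathbb R$.

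Along such a geodesic, $F(\gamma',\cdot)=0$ by (1.2). By (1.5), each $H(x,x)^{-1/2}$ is a positive concave function on $\mathbb R$, and hence constant. Thus $dH|_{\mathcal D}=0$ on $O'$, a contradiction.

**Step 4. The action is almost free.**

Suppose that some isotropy group has positive dimension. Consider the slice representation of its identity component. There is no facet, so the locally free part of the slice has a complement of codimension at least four, and is simply connected. The connection form has non-zero periods on the orbits, so it is not closed. By (1.2), the quotient cone is not flat.

This cone is a blow-up limit of $B$, with smooth convergence on the principal part. So its principal points are split. Take one at which its curvature $R$ is non-zero. The radial vector $\partial_r$ annihilates $R$. Therefore $R$ lives on one of the two planes, and $\partial_r$ lies in the other. But $\nabla_{\partial_r}R=-2R/r$, which contradicts the splitting of $\nabla R$.

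**Step 5. Conclusion.** Now $B$ is a closed $4$-orbifold, and $k\ge6$. By Step 3 the curvature operator of $B$ is non-negative, so its harmonic $2$-forms are parallel.

The map $\mathfrak t^*\to H^2(B;\mathbb R)$, $x\mapsto[x(F)]$, is injective. Indeed, a non-zero element of its kernel would give a closed $1$-form on $M$ with a non-zero period on an orbit. So $B$ has six independent parallel $2$-forms, and it is flat. By (1.2), $F=0$. This contradicts the injectivity, and the proof is complete. ∎

## References

[CG] J. Cheeger, D. Gromoll, *On the structure of complete manifolds of nonn-egative curvature*, Ann. of Math. 96 (1972).

[DES] Z. Dong, C. Escher, C. Searle, *Almost isotropy-maximal manifolds of non-negative curvature*, Trans. Amer. Math. Soc. 377 (2024).

[ES] C. Escher, C. Searle, *Torus actions, maximality, and non-negative curvature*, J. reine angew. Math. 780 (2021).

[Fa] F. Fang, *Positive quaternionic Kähler manifolds and symmetry rank*, arXiv:math/0308138.

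[Fl] L. Florit, *On the submanifolds with nonpositive extrinsic curvature*, Math. Ann. 298 (1994).

[FZ] L. Florit, F. Zheng, *On nonpositively curved Euclidean submanifolds: splitting results*, Comment. Math. Helv. 74 (1999).

[GaS] F. Galaz-García, C. Searle, *Low-dimensional manifolds with non-negative curvature and maximal symmetry rank*, Proc. Amer. Math. Soc. 139 (2011).

[GK] F. Galaz-García, M. Kerin, *Cohomogeneity-two torus actions on non-negatively curved manifolds of low dimension*, Math. Z. 276 (2014).

[GKR] F. Galaz-García, M. Kerin, M. Radeschi, *Torus actions on rationally elliptic manifolds*, Math. Z. 297 (2021).

[GrS] K. Grove, C. Searle, *Positively curved manifolds with maximal symmetry-rank*, J. Pure Appl. Algebra 91 (1994).

[HLW] Z. Hu, K. Liu, X. Wan, *Transverse rational curves and the LeBrun–Salamon conjecture*, arXiv:2610.10410.

[Mo] L. Mouillé, *Local symmetry rank bound for positive intermediate Ricci curvatures*, arXiv:1901.05039.

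[Op] OpenAI, *Contact Fano manifolds and the LeBrun–Salamon conjecture*, preprint (2026).

[Sp] W. Spindeler, *$S^1$-actions on 4-manifolds and fixed point homogeneous manifolds of nonnegative curvature*, thesis, Münster (2014).

[Wo] A. Wörner, *A splitting theorem for nonnegatively curved Alexandrov spaces*, Geom. Topol. 16 (2012).
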